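\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem,microtype}
\usepackage[hidelinks]{hyperref}
\setlist[enumerate]{leftmargin=2em,itemsep=2pt,topsep=3pt,label=(\roman*)}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Hp}{\mathbb H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cD}{\mathcal D}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\diag}{diag}
\title{The hot spots conjecture for thin 3-dimensional bodies:\\ convexity suffices and cannot be relaxed}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $K\subset\R^3$ be any smooth convex body with positive curvature. We prove the hot spots conjecture for all sufficiently eccentric linear images of $K$, whether flat or elongated. No symmetry is assumed. For flat images the result holds in all higher dimensions and for any fixed number of eigenvalues. Convexity cannot be relaxed: for every $\varepsilon>0$ there are arbitrarily flat smooth starlike domains in $\R^3$, with principal curvatures satisfying $\kappa_1>-\varepsilon\kappa_2$, whose first nonconstant Neumann eigenfunction attains both extrema only in the interior. In particular, the conjecture fails for mean-convex starlike domains. Both results rest on a fourth-order identity for eigenfunctions in a flat body.
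\end{abstract}

\section{Introduction}

An \emph{ovaloid} is a bounded convex domain with $C^\infty$ boundary and positive principal curvatures. For $K\subset\R^n\times\R$, put $K_\delta=\{(x,\delta\zeta):(x,\zeta)\in K\}$. We prove three theorems.

\begin{theorem}\label{ecc}
For every ovaloid $K\subset\R^3$ there is $M<\infty$ with the following property. If $T$ is an invertible linear map with $\|T\|\,\|T^{-1}\|\geq M$, then every eigenfunction $u$ for the first positive Neumann eigenvalue of $\Omega=TK$ satisfies
\begin{equation}\label{HS}
\min_{\partial\Omega}u<u(p)<\max_{\partial\Omega}u\qquad(p\in\Omega).
\end{equation}
\end{theorem}

\begin{theorem}\label{flat}
Let $K\subset\R^{n+1}$, $n\geq2$, be an ovaloid and let $\Lambda<\infty$. For all sufficiently small $\delta$, every Neumann eigenfunction of $\Omega=K_\delta$ with eigenvalue in $(0,\Lambda]$ satisfies \eqref{HS}.
\end{theorem}

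\begin{theorem}\label{counter}
For every $\varepsilon\in(0,1)$ there is a bounded, centrally symmetric $C^\infty$ domain $K\subset\R^3$, strictly starlike about $0$, such that the following hold for every $\delta\in(0,1]$.
\begin{enumerate}
\item At each point of $\partial K_\delta$, the principal curvatures $\kappa_1\leq\kappa_2$ satisfy
\begin{equation}\label{pinch}
\kappa_2>0,\qquad \kappa_1>-\varepsilon\min\{\kappa_2,\ 1/\diam K_\delta\}.
\end{equation}
In particular, the mean curvature is positive.
\item The first positive Neumann eigenvalue of $K_\delta$ is simple, and its eigenfunction attains neither its maximum nor its minimum on $\partial K_\delta$.
\end{enumerate}
\end{theorem}

Property \eqref{HS} for first eigenfunctions is the hot spots conjecture of Rauch \cite{Rauch}. Kawohl \cite{Kawohl} proposed it for convex domains. In the plane it can fail when the domain has holes \cite{BW,BassBurdzy,BurdzyOneHole}. After partial results that include \cite{BB,JN,ABlip,JM}, OpenAI \cite{OpenAI} gave a proof for smooth simply connected planar domains, and Ba\~nuelos \cite{Banuelos} extended it to Lipschitz boundaries. None of these results is used below.

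De Dios Pont \cite{deDios} showed that convexity is not sufficient in very high dimensions. In dimension three, counterexamples homeomorphic to a ball are discussed in \cite{DHT}, and Atar and Burdzy \cite{AB} constructed a starlike one. Their domain is a ball carrying a fine network of long radial walls. It has reentrant edges and is far from convex. Theorem~\ref{counter} strengthens their failure of \eqref{HS}: no lower bound on $\kappa_1/\kappa_2$ short of convexity restores the conjecture, even for smooth starlike domains.

The positive results in $\R^3$ that we know of require special structure. They cover cylinders \cite{Kawohl}, certain long rotationally symmetric domains \cite{CLW}, and domains whose normal vectors have at most two nonzero coordinates and obey sign conditions \cite{Yang,KR}. Thin two-dimensional strips of constant width were treated by Krej\v{c}i\v{r}\'{\i}k and Tu\v{s}ek \cite{KT}. Theorem~\ref{ecc} starts from an arbitrary ovaloid and proves the conjecture for all its linear images outside a family that is compact up to similarity. It does not settle the conjecture for all convex bodies in $\R^3$. The number $M$ depends on $K$ and is obtained by compactness.

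\subsection{Notation}

Points of $\R^{n+1}$ are written $(x,\zeta)$ with $x\in\R^n$. Variables used as subscripts denote partial derivatives, and $D^2$ denotes the Hessian. The outer unit normal is $\nu$, and the principal curvatures of a ball are positive. A smooth domain is \emph{strictly starlike about $0$} if $p\cdot\nu(p)>0$ on its boundary. Neumann eigenvalues are listed with multiplicity as $0=\lambda_0<\lambda_1\leq\cdots$, and eigenfunctions are real.

The unit disc in $\R^2$ is $B$. It has polar coordinates $(s,\theta)$, and $e=(1,0)$. In arguments about a sequence we pass to subsequences without comment and often drop the index. Constants in estimates never depend on that index.

\subsection{Outline and organization}

Eigenfunctions of a flat body with half-thickness $\delta h(x)$ converge to eigenfunctions $u(x)$ of a problem with weight $h$. This is classical; see \cite{HR}. Weighted limits are also the basis of \cite{AB,deDios}. The limit does not decide \eqref{HS}, because it is constant on vertical segments. We show that, over an interior maximum of $u$, the question is decided at order $\delta^4$ by the sign of
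\[
\tr(D^2u\,D^2h).
\]
For an ovaloid the sign is positive, and this sends the maximum to the boundary. There is no need to know where the maximum of $u$ lies. For the counterexample we make the sign negative. Finitely many small dents at widely separated scales move the maximum of $u$ off the rim and place it at a saddle point of the graph of $h$.

Section~\ref{domains} describes the domains and Section~\ref{limits} the limiting problems. Six lemmas are stated in Section~\ref{aux}. The theorems are deduced from them in Section~\ref{proofs}, and the lemmas are proved in Section~\ref{lemmaproofs}.

\section{Construction of the domains}\label{domains}

\subsection{Ovaloids as regions between two graphs}\label{graphs}

Let $D\subset\R^n$ be the projection of an ovaloid $K$, so that $K=\{x\in D,\ \zeta_-(x)<\zeta<\zeta_+(x)\}$. Put
\begin{equation}\label{Phi}
m=\frac{\zeta_++\zeta_-}2,\qquad h=\frac{\zeta_+-\zeta_-}2,\qquad \varphi=h^2,\qquad \Phi=(\zeta-m)^2-\varphi.
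\end{equation}
Then $K=\{\Phi<0\}$. The part of $\partial K$ over $\partial D$ is the \emph{rim}. The functions $m,\varphi$ extend smoothly across $\partial D$, where $\varphi=0$ and $\nabla\varphi\neq0$. Moreover,
\begin{equation}\label{convex}
D^2h<0\ \text{ where }\varphi>0,\qquad D^2\varphi<0\ \text{ on }(\nabla\varphi)^\perp\text{ where }\varphi=0.
\end{equation}

Only the statements at the rim need justification. After a rotation of $x$, write $K$ locally as $x_1>g(x',\zeta)$ with $D^2g>0$. The function $g_0(x')=\min_\zeta g$ has positive definite Hessian. The Morse lemma with parameters gives $\zeta_\pm=\psi(x',\pm\sqrt{x_1-g_0})$, where $\psi$ is smooth and has positive derivative in its last variable. Whitney's theorem \cite{Whitney} says that a smooth even function of $\sigma$ is a smooth function of $\sigma^2$, with bounds on derivatives. Hence $m$ is smooth and $\varphi$ is a smooth positive multiple of $x_1-g_0$. The same argument shows that if the bodies converge smoothly over a bounded region, then so do $m$ and $\varphi$, along a subsequence.

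\subsection{Profiles and dents}\label{profiles}

The rest of this section concerns Theorem~\ref{counter}. Fix $\varepsilon\in(0,1)$. A symmetric $2\times2$ matrix with eigenvalues $k_1\leq k_2$ is \emph{pinched} if $k_1>-\varepsilon k_2$. This forces $k_2>0$. Pinched matrices form an open cone, which is preserved by adding positive semidefinite matrices.

A \emph{profile} is a positive function $h\in C^\infty(\overline B)$, even in $x_1$ and in $x_2$, such that
\begin{enumerate}
\item $x\cdot\nabla h\leq0$ and $-D^2h$ is pinched on $\overline B$;
\item near $\partial B$, the function $h$ is radial and $D^2h<0$.
\end{enumerate}

Let $\Hp=\{(t,y):t>0\}$. Fix a smooth positive function $\rho$ on $[0,\infty)$ with
\[
\rho'>0,\ \ \rho''<0\ \text{ on }[0,1),\qquad \rho=1\ \text{ on }[1,\infty).
\]
Let $\cQ$ be the space of $q\in C_c^\infty((0,1)\times\R)$ that are even in $y$ and satisfy $\int_\Hp\rho q=0$. For $q\in\cQ$ put
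\[
k(t,y)=\rho(t)\bigl(1+q(t,y)\bigr).
\]
We call $q$ a \emph{dent} if $k>0$ and, on the support of $q$, $k_t>0$ and $-D^2k$ is pinched. For any $q\in\cQ$, the function $\tau q$ is a dent when $|\tau|$ is small.

Given a profile $h$, a dent $q$ and a small $r>0$, define
\begin{equation}\label{insert}
h_r^q=h+h(e)\bigl(k(t,y)-1\bigr),\qquad t=\frac{1-s}r,\quad y=\frac\theta r,
\end{equation}
for $|\theta|\leq\pi/2$, and extend evenly in $x_1$. This is again a profile for small $r$. Indeed, $h_r^0-h$ is radial, concave and nonincreasing in $s$. On the support of $q$ we have $r^2D^2h_r^q\to h(e)D^2k$, in the frame $(-e_1,e_2)$, and $r\,x\cdot\nabla h_r^q\to-h(e)k_t$, uniformly as $r\to0$.

\subsection{From a profile to a body}\label{body}

For small $b>0$, extend a profile $h$ radially to $|x|<1+b$. Keep $h_s<0$ and $h_{ss}<0$, and make $h^2$ a positive constant multiple of $1+b-s$ near $s=1+b$. Put
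\[
K^b=\{(x,\zeta):|x|<1+b,\ |\zeta|<h(x)\}.
\]
Each $K^b_\delta$ is smooth, symmetric in the coordinate planes, and strictly starlike because $h-x\cdot\nabla h>0$. Its principal curvatures are positive except over a compact subset of $B$ that does not depend on $b$ or $\delta$. Over $\overline B$, the numbers $\kappa_i/\delta$ converge uniformly to the eigenvalues of $-D^2h$. Thus \eqref{pinch} holds for all small $\delta$.

\section{The limiting problems}\label{limits}

\subsection{Thin sequences}

Suppose $-\Delta v=\lambda v+c$ in $K_\delta$, with zero normal derivative. Put $U(x,\zeta)=v(x,\delta\zeta)$, $X=\nabla_xU$ and $Z=\delta^{-2}U_\zeta$. Then
\begin{equation}\label{thin}
\Delta_xU+Z_\zeta=-(\lambda U+c)\ \text{ in }\{\Phi<0\},\qquad
\nabla_x\Phi\cdot X+\Phi_\zeta Z=0\ \text{ on }\{\Phi=0\}.
\end{equation}
We need this problem locally and for varying bodies. A \emph{thin sequence} over an open set $O\subset\R^n$ consists of
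\begin{enumerate}
\item positive numbers $\delta_j\to0$ and real numbers $\lambda_j\to\lambda$, $c_j\to c$;
\item functions $m_j\to m$ and $\varphi_j\to\varphi$ in $C^\infty(O)$, with $\nabla\varphi\neq0$ on $\{\varphi=0\}$;
\item smooth solutions $U_j$ of the corresponding problems \eqref{thin} on $\{x\in O,\ \Phi_j\leq0\}$, bounded in $L^2$ over each compact subset of $O$.
\end{enumerate}
Here $\Phi_j$ is given by \eqref{Phi}. Points where $\Phi_j<0$ are called \emph{interior}, and $h=\sqrt\varphi$.

\subsection{The weighted problem in the disc}

For a profile $h$, let $\lambda_i(h)$ be the eigenvalues of
\begin{equation}\label{weighted}
-\dv(h\nabla u)=\lambda hu\ \text{ in }B,\qquad u_s=0\ \text{ on }\partial B.
\end{equation}
We say that $h$ has \emph{type} $A\in(0,1)$ if $\lambda_1(h)$ is simple and has an eigenfunction, odd in $x_1$ and even in $x_2$, with
\[
u(e)=1>u(x)\quad(x\in\overline B\setminus\{e\}),\qquad -u_{\theta\theta}(e)=A\lambda_1(h).
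\]
Thus $A$ is the tangential share of $-\Delta u$ at the maximum. The aim is to increase $A$ until the normal share $1-A$ is too small to hold the maximum on $\partial B$.

\subsection{The problem in the half-plane}\label{halfplane}

Define $W$ by $W(0)=0$ and $\rho W'=\int_0^t\rho$. Then $W\geq\rho(0)t^2/2$. For $A\in[0,1]$, the function
\[
w_A^0=(1-A)W(t)+Ay^2/2
\]
solves $\dv(\rho\nabla w)=\rho$ in $\Hp$, with $w_t=0$ on $\partial\Hp$.

Let $\cD$ be the space of functions on $\Hp$ with square-integrable gradient. For a dent $q$, let $v\in\cD$ solve
\begin{equation}\label{corrector}
\int_\Hp k\nabla v\cdot\nabla\psi=-\int_\Hp\rho q\,(\nabla w_A^0\cdot\nabla\psi+\psi)\quad(\psi\in\cD),\qquad v(0)=0.
\end{equation}
The right side vanishes on constants, so the Poincar\'e inequality and the Lax--Milgram theorem give a unique solution. It is smooth on $\overline\Hp$ and even in $y$. Put $w_A^q=w_A^0+v$. This function is affine in $A$ and satisfies
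\[
\dv(k\nabla w_A^q)=k\ \text{ in }\Hp,\qquad \partial_tw_A^q=0\ \text{ on }\partial\Hp,\qquad \nabla w_A^q(0)=0.
\]
If $Q\subset\overline\Hp$ is a compact rectangle containing the support of $q$, testing with $(\pm v-\max_Q|v|)_+$ shows that $|v|\leq\max_Q|v|$ everywhere.

Now let $q\in\cQ$ be arbitrary, and let $v_1$ solve \eqref{corrector} with $\rho$ in place of $k$. Thus
\begin{equation}\label{first}
-Lv_1=\nabla q\cdot\nabla w_A^0,\qquad L=\rho^{-1}\dv(\rho\nabla\,\cdot\,).
\end{equation}
The energy estimate, local elliptic estimates and the same truncation give
\begin{equation}\label{expand}
w_A^{\tau q}=w_A^0+\tau v_1+O(\tau^2)\quad\text{in }L^\infty(\Hp)\text{ and in }C^2_{\rm loc}(\overline\Hp),
\end{equation}
uniformly in $A\in[0,1]$.

\section{Auxiliary results}\label{aux}

Lemmas~\ref{reg}--\ref{grad} are used for the positive results. All the lemmas except Lemma~\ref{rim} are used for the counterexample.

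\begin{lemma}[Uniform regularity]\label{reg}
For a thin sequence, all derivatives of $U_j$ and $Z_j$ are bounded on $\{\Phi_j\leq0\}$, uniformly in $j$, over each compact subset of $O$.
\end{lemma}

\noindent The bounds include the rim. After extending the functions across the boundary, we may therefore assume that $U_j$ and $Z_j$ converge with all derivatives. The limit of $U_j$ does not depend on $\zeta$. It is denoted by $u(x)$ in the next two lemmas.

\begin{lemma}[The fourth-order identity]\label{fourth}
In a thin sequence, let $p_j=(x_j,\zeta_j)$ be an interior or boundary point with $\nabla U_j(p_j)=0$. Suppose $x_j\to x_0\in O$ and $\varphi(x_0)>0$. Then $\Delta u(x_0)=-(\lambda u(x_0)+c)$. For large $j$ there is a smooth curve $(x(\zeta),\zeta)$, $z_-\leq\zeta\leq z_+$, through $p_j$, with its endpoints on the boundary and its other points interior, along which $f(\zeta)=U_j(x(\zeta),\zeta)$ satisfies $f'(z_\pm)=0$ and
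\begin{equation}\label{key}
\delta_j^{-4}f''''\longrightarrow-\frac{2}{h}\tr(D^2u\,D^2h)\Big|_{x_0}\qquad\text{uniformly}.
\end{equation}
If $m_j=0$ and $U_j$ is even in $\zeta$, then $z_-=-z_+$ and $f$ is even.
\end{lemma}

\begin{lemma}[No interior maxima near a convex rim]\label{rim}
In a thin sequence, suppose that $\varphi(x_0)=0$, that \eqref{convex} holds at $x_0$, and that $\lambda u(x_0)+c>0$. Then there is no sequence of interior local maximum points $(x_j,\zeta_j)$ of $U_j$ with $x_j\to x_0$.
\end{lemma}

\begin{lemma}[A gradient estimate]\label{grad}
Let $u$ be a Neumann eigenfunction of a smooth bounded domain, with $\lambda>0$ and $|u|\leq1$. Each maximum point of $|\nabla u|^2+\lambda(u+2)^2$ is either a critical point of $u$ or a boundary point with a nonpositive principal curvature. In particular, in an ovaloid,
\begin{equation}\label{gradbound}
|\nabla u|^2\leq6\lambda(\max u-u).
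\end{equation}
\end{lemma}

\begin{lemma}[Inserting a dent]\label{insertion}
Let $h$ have type $A$ and let $q$ be a dent. For small $r$, the eigenvalue $\lambda_1(h_r^q)$ is simple and has an eigenfunction $u_r$, odd in $x_1$ and even in $x_2$, with $u_r(e)=1$. Its maximum points lie within $Cr$ of $e$. In the coordinates \eqref{insert},
\begin{equation}\label{blowup}
\frac{1-u_r}{\lambda_1(h)\,r^2}\longrightarrow w_A^q\quad\text{in }C^2_{\rm loc}(\overline\Hp).
\end{equation}
If $w_A^q\geq c(t^2+y^2)$ for some $c>0$, then $h_r^q$ has a type $A_r$ for small $r$, and $A_r\to\partial_y^2w_A^q(0)$.
\end{lemma}

\begin{lemma}[Two kinds of dent]\label{dents}\leavevmode
\begin{enumerate}
\item For each $A_*\in(0,1)$ there are a dent $q$ and $c>0$ such that, for all $A$ near $A_*$,
\[
w_A^q\geq c(t^2+y^2),\qquad \partial_y^2w_A^q(0)>A_*.
\]
\item There are a dent $q$ and a closed disc $N\subset\Hp$ such that, for all $A\leq1$ near $1$,
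\[
\inf_{\overline\Hp\setminus N}w_A^q>\min_Nw_A^q,\qquad \tr(D^2w_A^q\,D^2k)>0\ \text{ on }N.
\]
\end{enumerate}
\end{lemma}

\section{Proofs of the main theorems}\label{proofs}

\subsection{A local principle, and the proof of Theorem~\ref{flat}}\label{principle}

If $f'$ vanishes at $z_-<z_0<z_+$, the interpolation formula gives
\begin{equation}\label{interp}
f'(\zeta)=\tfrac16(\zeta-z_-)(\zeta-z_0)(\zeta-z_+)f''''(\xi),\qquad \xi=\xi(\zeta)\in[z_-,z_+].
\end{equation}
We use it to prove the following statement.

\begin{quote}
$(*)$ In a thin sequence whose limit satisfies \eqref{convex}, interior local maximum points cannot accumulate over a point $x_0\in O$ with $\lambda u(x_0)+c>0$.
\end{quote}

If $\varphi(x_0)=0$, this is Lemma~\ref{rim}. Suppose such points accumulate over $x_0$ and $\varphi(x_0)>0$. Then $D^2u(x_0)\leq0$, and its trace is negative by Lemma~\ref{fourth}. Since $D^2h<0$, we have $\tr(D^2u\,D^2h)>0$, so $f''''<0$ for large $j$. Formula \eqref{interp} with $z_0=\zeta_j$ shows that $f'$ has the sign of $\zeta-\zeta_j$ on $(z_-,z_+)$. Thus $f$ has a strict minimum at $\zeta_j$, a contradiction. This proves $(*)$.

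Now let ovaloids $K^{(j)}$ converge smoothly to an ovaloid, and let $\delta_j\to0$. Take eigenfunctions of $K^{(j)}_{\delta_j}$ with eigenvalues in $(0,\Lambda]$, and normalize their pullbacks $U_j$ in $L^2(K^{(j)})$. They form a thin sequence with $c=0$. The limit $u$ has norm one and mean zero on the limiting body. Hence $\max u>0$ and $\lambda\geq\int|\nabla u|^2>0$. Maximum points of $U_j$ accumulate only over maximum points of $u$. By $(*)$, they all lie on the boundary for large $j$. Replacing $U_j$ by $-U_j$ treats the minima. This proves Theorem~\ref{flat}, and also its version for a converging sequence of ovaloids.\hfill$\square$

\subsection{Proof of Theorem~\ref{ecc}: reduction to a tip}

Suppose the theorem fails. By the singular value decomposition, there are rotated copies $K^{(j)}$ of $K$, converging smoothly, and domains
\[
\Omega_j=\diag(1,\alpha_j,\beta_j)K^{(j)},\qquad 1\geq\alpha_j\geq\beta_j\to0,
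\]
with first eigenfunctions $u_j$ that attain their maxima $M_j$ at interior points $p_j$. If $\alpha_j$ has a positive limit, Section~\ref{principle} applied to $\diag(1,\alpha_j,1)K^{(j)}$ gives a contradiction. So assume $\alpha_j\to0$. Write $\lambda_j$ for the first positive eigenvalue of $\Omega_j$, and normalize by $\max|u_j|=1$.

Let $S(x_1)$ be the area of the section of the limiting body at $x_1$. Test functions that depend only on $x_1$ show that
\[
\limsup_j\lambda_j\leq\lambda_*:=\inf\Big\{\int S\psi'^2\Big/\int S\psi^2:\ \psi\text{ Lipschitz},\ \psi\neq0,\ \int S\psi=0\Big\}.
\]
By \eqref{gradbound} the gradients $\nabla u_j$ are bounded. The pullbacks of $u_j$ to $K^{(j)}$ therefore converge uniformly to a Lipschitz function $u(x_1)$ with $\max|u|=1$ and $\int Su=0$. By lower semicontinuity, $u$ attains the infimum and $\lambda_j\to\lambda_*>0$.

The function $u$ is monotone, since otherwise a primitive of $|u'|$ would have the same energy and a larger variance. The Euler equation $Su'=-\lambda_*\int_{-\infty}^{x_1}Su$ then makes it strictly monotone. It follows that $M_j\to\max u>0$ and that $p_j$ approaches one end of the body.

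After a reflection and translations, this end is the point of least $x_1$, and it lies at the origin for every $j$. Near it,
\[
K^{(j)}=\{x_1>g_j(x_2,x_3)\},\qquad g_j(0)=0,\quad\nabla g_j(0)=0.
\]
The $g_j$ converge smoothly, and the quadratic part $G$ of their limit is positive definite. Let $t_j\to0$ be the first coordinate of $p_j$.

\subsection{Proof of Theorem~\ref{ecc}: the three scales at the tip}

If $t_j/\alpha_j^2\to\infty$, put $s_j=t_j$. If $t_j/\alpha_j^2$ is bounded, put $s_j=\alpha_j^2$. In both cases $\hat p_j=p_j/s_j$ is bounded. On the convex domain $\Omega_j/s_j$ define
\[
w_j(x)=\frac{M_j-u_j(s_jx)}{\lambda_jM_js_j^2}.
\]
Then $w_j$ has zero normal derivative, $w_j\geq0=w_j(\hat p_j)$, and $|\nabla w_j|^2\leq Cw_j$ by \eqref{gradbound}. Consequently
\begin{equation}\label{tip}
\Delta w_j=1-\lambda_js_j^2w_j,\qquad w_j+|\nabla w_j|^2\leq C|x-\hat p_j|^2.
\end{equation}

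\textbf{Case 1: $t_j/\alpha_j^2\to\infty$.} Stretch $x_2$ and $x_3$ by the large factors $\sqrt{s_j}/\alpha_j$ and $\sqrt{s_j}/\beta_j$. The domains converge to $\{x_1>G\}$, whose sections have area proportional to $x_1$. By \eqref{tip}, $w_j$ converges locally uniformly to a function $w(x_1)\geq0$ with $w(1)=0$. Testing the equation with $\psi(x_1)$, $\psi\in C_c^\infty(\R)$, gives
\[
\int_0^\infty x_1w'\psi'\,dx_1=-\int_0^\infty x_1\psi\,dx_1 .
\]
Thus $w'=x_1/2$, which is incompatible with a minimum at $1$.

In the remaining cases $s_j=\alpha_j^2$. Put $\delta_j=\beta_j/\alpha_j$. Locally, $\Omega_j/s_j$ is the compression by $\delta_j$, in the last variable, of
\[
\{x_1>\alpha_j^{-2}g_j(\alpha_jx_2,\alpha_j\zeta)\}.
\]
These sets converge smoothly to the paraboloid $\{x_1>G(x_2,\zeta)\}$, which satisfies \eqref{convex}.

\textbf{Case 2: $\delta_j\to0$.} The functions $-w_j(x_1,x_2,\delta_j\zeta)$ form a thin sequence with $\lambda=0$ and $c=1$. They have interior maxima in a bounded set. This contradicts $(*)$.

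\textbf{Case 3: $\delta_j\to\delta_0>0$.} Now $w_j$ converges smoothly up to the boundary to a Neumann solution of $\Delta w=1$ in $\Pi=\{x_1>G(x_2,x_3/\delta_0)\}$. By Euler's identity for $G$, another such solution is
\[
w_*=x_1^2/4+(x_2^2+x_3^2)/8 .
\]
Let $v=w-w_*$ and $E(t)=\int_{\Pi\cap\{x_1<t\}}|\nabla v|^2$. The flux of $v$ through each section is zero, and the section at $x_1=t$ is convex with diameter at most $C\sqrt t$. If $\bar v$ is the mean of $v$ there, the Poincar\'e inequality gives
\[
E(t)=\int_{\Pi\cap\{x_1=t\}}(v-\bar v)\,\partial_1v\leq C\sqrt t\,E'(t).
\]
So either $E=0$ or $E$ grows at least like $e^{c\sqrt t}$. The second alternative is excluded by \eqref{tip}. Hence $w-w_*$ is constant. It follows that $\hat p_j\to0$ and that $D^2w_j>0$ in a fixed neighborhood of $0$. Let $\hat q_j$ be a boundary point nearest to $\hat p_j$. Integrating the second derivative along the segment from the critical point $\hat p_j$ to $\hat q_j$ gives $\partial_\nu w_j(\hat q_j)>0$. This contradiction completes the proof.\hfill$\square$

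\subsection{Proof of Theorem~\ref{counter}: choosing the profile}

We first show that some profile has a type. For the constant weight, $\lambda_1=\lambda\approx3.39$, with eigenfunctions $F(s)\cos\theta$ and $F(s)\sin\theta$, where $F(s)=J_1(\sqrt\lambda\,s)$. The first has a unique maximum at $e$, with negative definite Hessian and tangential share $1/\lambda$. Put
\[
h=1+\tau(\chi-C|x|^2).
\]
Here $\chi\in C_c^\infty(B)$ is nonnegative, nonzero, even in both variables and supported close to $\pm e$. The constant $C$ is chosen so that $D^2h<0$. Then $h$ is a profile for small $\tau>0$. Each of the two eigenvalues is simple within its parity class. The difference of their derivatives at $\tau=0$ is a positive multiple of
\[
\int_B\chi\,\cos2\theta\,\bigl(F'^2-F^2/s^2-\lambda F^2\bigr)\,dx<0 .
\]
So $\lambda_1(h)$ is simple for small $\tau>0$, and its eigenfunction tends to $F\cos\theta$ in $C^2(\overline B)$. Its gradient vanishes at $e$, by symmetry and the boundary condition. Hence $h$ has a type.

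Let $A_*$ be the supremum of the types of all profiles. Suppose $A_*<1$. Take the dent of Lemma~\ref{dents}(i) and a profile $h$ whose type is near $A_*$. By Lemma~\ref{insertion}, $h_r^q$ has type greater than $A_*$ for small $r$. This is impossible, so $A_*=1$.

Now take the dent of Lemma~\ref{dents}(ii) and a profile whose type is near $1$. By Lemma~\ref{insertion}, for small $r$ all maximum points of $u_r$ have $(t,y)\in N$. On that set, $r^2\tr(D^2u_r\,D^2h_r^q)$ converges uniformly to a negative multiple of $\tr(D^2w_A^q\,D^2k)$. Fix such an $r$ and rename the result. We have obtained a profile $h$ such that $\lambda_1(h)$ is simple, its eigenfunction $u$ is odd in $x_1$, and
\begin{equation}\label{goal}
x_0\in B\quad\text{and}\quad\tr(D^2u\,D^2h)(x_0)<0\qquad\text{for every maximum point $x_0$ of $u$.}
\end{equation}

\subsection{Proof of Theorem~\ref{counter}: passing to the body}

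Let $b_j,\delta_j\to0$ in any manner, and put $\Omega_j=K^{b_j}_{\delta_j}$. Consider eigenfunctions of $\Omega_j$ with bounded eigenvalues and supremum norm one. Their pullbacks $U_j$ form a thin sequence over $B$. By Lemma~\ref{reg}, their gradients $(X,\delta_jZ)$ in $\Omega_j$ are bounded over compact subsets of $B$. This covers every boundary point with a nonpositive principal curvature. Lemma~\ref{grad} then bounds the gradients throughout $\Omega_j$.

Each point of $K^{b_j}$ is joined to the part over $\overline B$ by a horizontal segment of length at most $b_j$ inside $K^{b_j}$. Hence $U_j$ converges uniformly to a function of $x$ with supremum norm one. Testing with functions of $x$ shows that the limit solves \eqref{weighted}. Orthogonality passes to the limit, and test functions of $x$ give $\limsup_j\lambda_i(\Omega_j)\leq\lambda_i(h)$. Therefore $\lambda_i(\Omega_j)\to\lambda_i(h)$ for each $i$.

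In particular, $\lambda_1(\Omega_j)$ is simple for large $j$. With a suitable normalization its eigenfunctions satisfy $U_j\to u$. Simplicity makes $U_j$ even in $\zeta$ and odd in $x_1$.

Suppose $U_j$ attains its maximum at a boundary point $p_j$ for infinitely many $j$. Then $\nabla U_j(p_j)=0$, and $p_j$ accumulates over a point $x_0$ as in \eqref{goal}. By symmetry, we may take $p_j$ on the upper surface. Lemma~\ref{fourth} gives an even function $f$ with $f'(\pm z_+)=0$ and $f''''>0$. By \eqref{interp} with $z_0=0$, we have $f'<0$ on $(0,z_+)$. Thus
\[
f(0)>f(z_+)=U_j(p_j),
\]
a contradiction. Oddness gives the same conclusion for the minimum.

Since the sequences were arbitrary, assertion (ii) holds for $K^b_\delta$ whenever $b$ and $\delta$ are both small. Assertion (i) was checked in Section~\ref{body}. Take $K=K^b_{\delta_0}$ with $b,\delta_0$ small.\hfill$\square$

\section{Proofs of the auxiliary results}\label{lemmaproofs}

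Sobolev, trace and Poincar\'e inequalities, and elliptic estimates for the Neumann problem on fixed smooth domains, are used without further reference.

\subsection{Proof of Lemma~\ref{reg}}

The assertion is local in $x$, and neighborhoods may shrink during the proof. We assume $\delta\leq1$.

\paragraph{1. An estimate in a slab.}
Let $Q_r=\{|x|<r,\ |\eta|<1\}$ and $0<\vartheta\leq1$. Suppose $V$ is smooth on $\overline Q_2$ and solves
\[
\dv(\mathcal A\nabla V)+\vartheta^{-2}\beta(x)V_{\eta\eta}+\beta_0V=f,
\]
with conormal derivative $g$ on $\eta=\pm1$. Assume that $\mathcal A$ is symmetric and nonnegative, that $\beta$ and $\mathcal A+\beta\,e_\eta\otimes e_\eta$ are uniformly positive, and that $\mathcal A,\beta,\beta_0$ are bounded with all derivatives. Then for each $l$ there are $l'$ and $C$, independent of $\vartheta$, such that
\begin{equation}\label{slab}
\|V\|_{C^l(Q_1)}\leq C\bigl(\|V\|_{L^2(Q_2)}+\|f\|_{C^{l'}}+\|g\|_{C^{l'}}\bigr).
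\end{equation}
Indeed, the energy form is comparable to $|\nabla_xV|^2+\vartheta^{-2}V_\eta^2$, and it dominates the forms obtained by differentiating its coefficients in $x$. Differentiate the weak equation in $x$ and test with $\chi(x)^2\partial_x^\alpha V$, where $\chi$ is a cutoff. Induction on $|\alpha|$ bounds every $\partial_x^\alpha V$ in this energy. Next, the equation expresses $(\mathcal A^{\eta\eta}+\vartheta^{-2}\beta)V_{\eta\eta}$ through terms that are free of $\vartheta$ and contain at most one $\eta$-derivative of $V$. The reciprocal of that coefficient is bounded with all derivatives. Induction on the number of $\eta$-derivatives gives \eqref{slab}.

Where $\varphi>0$, the substitution $\eta=(\zeta-m)/h$ and \eqref{slab} bound all derivatives of $U$. It remains to treat the rim and the function $Z$.

\paragraph{2. Coordinates at the rim.}
Put $t=\varphi(x)$ and $\sigma=\zeta-m(x)$. Complete $t$ to a coordinate system by $n-1$ of the Cartesian coordinates, denoted by $y$. The body becomes $\{\sigma^2<t\}$. Write \eqref{thin} as $\cL U=-c$ in the interior and $\cB U=0$ on the boundary. With $\mu(y)=|\nabla\varphi|^2$ at $t=0$, put
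\[
\cL_0=\mu\partial_t^2+\delta^{-2}\partial_\sigma^2,\qquad \cB_0=-\mu\partial_t+2\delta^{-2}\sigma\partial_\sigma .
\]
The operators $\cL_1=\cL-\cL_0$ and $\cB_1=\cB-\cB_0$ have coefficients bounded with all derivatives. The coefficient of $\partial_t^2$ in $\cL_1$ and that of $\partial_t$ in $\cB_1$ vanish at $t=\sigma=0$.

Give $t$ weight $2$, give $\sigma$ and $\delta$ weight $1$, and put $d=(t+\delta^2)^{1/2}$. A sequence of functions belongs to $S^\gamma$ if
\[
|\partial_t^i\partial_\sigma^l\partial_y^\alpha F|\leq C_{il\alpha}\,d^{\gamma-2i-l}\qquad\text{for all }i,l,\alpha.
\]
Boundary data belong to $S^\gamma$ if they are restrictions of such functions. Then
\begin{equation}\label{lower}
\cL_1S^\gamma\subset S^{\gamma-3},\qquad \cB_1S^\gamma\subset S^{\gamma-1}.
\end{equation}

Cover $\{\sigma^2<t\}$ by the pieces $\Pi_s=\{s<t<4s\}$ for $s>\delta^2$ and $\Pi_{\delta^2}=\{t<4\delta^2\}$. On a piece, measure $t$ and $y$ in units of $s$ and $\sigma$ in units of $\sqrt s$. For $s>\delta^2$, the substitution $\eta=\sigma/\sqrt t$ turns the pair $(s^2\cL,s\cB)$, up to smooth positive factors, into a slab problem with $\vartheta=\delta/\sqrt s$. For $s=\delta^2$ the pair is a uniformly elliptic Neumann problem on a fixed smooth domain. So an estimate of the form \eqref{slab} holds on every rescaled piece, with a slightly larger piece on the right side. The same is true of $(s^2\cL_0,s\cB_0)$ for fixed $y$.

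\paragraph{3. A first estimate.}
The derivatives $\partial_y$ are tangent to the boundary. The energy argument of Step~1, followed by the Sobolev embedding in $y$, gives for every $y$ and every $V=\partial_y^\alpha U$
\begin{equation}\label{section}
\iint\bigl(V^2+|\nabla_{t,y}V|^2+\delta^{-2}V_\sigma^2\bigr)\,dt\,d\sigma\leq C_\alpha .
\end{equation}
The piece $\Pi_s$ has area comparable to $s^{3/2}$, and $\delta\leq\sqrt s$. On its product with a $y$-ball of radius $s$, the rescaled gradient of $V$ therefore has $L^2$ norm $O(s^{1/4})$, and the mean of $V$ is $O(s^{-3/4})$.

Apply \eqref{slab} to $V$ minus its mean, by induction on $|\alpha|$. The commutators of $\partial_y^\alpha$ with $\cL$ and $\cB$ contain no $\delta^{-2}$ and act on functions already estimated. We find that every rescaled derivative of $V$ of positive order is $O(s^{1/4})$. Summing over a dyadic chain of pieces shows that $U_0(y)=U|_{t=\sigma=0}$ is bounded with all derivatives and that
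\[
U-U_0\in S^{1/2}.
\]

\paragraph{4. An approximate solution.}
Fix an integer $N\geq2$. We construct a polynomial $P$ in $(t,\sigma,\delta)$, with coefficients depending on $y$ and bounded with all derivatives, such that
\begin{equation}\label{approx}
P|_{t=\sigma=0}=U_0,\qquad \delta^2\text{ divides }P_\sigma,\qquad \cL P+c\in S^{N-4},\qquad \cB P|_{t=\sigma^2}\in S^{N-2}.
\end{equation}

Let $f(t,\sigma)$ and $g(\sigma)$ be homogeneous polynomials of weights $i-4$ and $i-2$, where $i\geq2$. A polynomial of negative weight is zero. Try $p(t)+\delta^2V(t,\sigma)$, with
\[
V(t,0)=0,\qquad V_\sigma=\int_0^\sigma f\,d\sigma-\mu\sigma p''(t)+p_1(t).
\]
Its image under $\cL_0$ is $f+\delta^2\mu V_{tt}$. Its image under $\cB_0$ on the boundary is $g-\delta^2\mu V_t$, provided that
\[
-\mu(p'+2tp'')+2\sigma p_1=g-2\sigma\int_0^\sigma f\,d\sigma\qquad\text{at }t=\sigma^2.
\]
The right side is a multiple of $\sigma^{i-2}$. For even $i$, solve with $p$ a multiple of $t^{i/2}$ and $p_1=0$. For odd $i$, solve with $p=0$ and $p_1$ a multiple of $t^{(i-3)/2}$. The remaining errors are $\delta^2$ times data of the same kind, with $i-2$ in place of $i$. After finitely many repetitions we have an exact polynomial solution of weight $i$ for $(\cL_0,\cB_0)$. Data containing powers of $\delta$ are handled by linearity.

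Start with $P=U_0$. Suppose that the Taylor series in $(t,\sigma,\delta)$ of the interior and boundary errors begin at weights at least $i-4$ and $i-2$. This holds initially for $i=2$. Cancel the terms of those weights by a solution of weight $i$ as above. Since $\cL_1$ and $\cB_1$ lower weights by at most $3$ and $1$, the same supposition now holds for $i+1$. This proves \eqref{approx}.

\paragraph{5. Decay of the remainder.}
The function $R=U-P$ belongs to $S^{1/2}$, vanishes on the rim, and satisfies \eqref{section} with all its $y$-derivatives. Suppose $R\in S^{\gamma-1}$, where $3/2\leq\gamma\leq N$. By \eqref{lower} and \eqref{approx},
\begin{equation}\label{data}
\cL_0R\in S^{\gamma-4},\qquad \cB_0R|_{t=\sigma^2}\in S^{\gamma-2}.
\end{equation}
We show that $R\in S^\gamma$ by an energy argument of Saint-Venant type; compare \cite{OY}.

Fix $y$ and $s\geq4\delta^2$. Let $\bar R$ be the mean of $R$ on $\{t=s\}$, and put $E(s)=\iint_{t<s}(\mu R_t^2+\delta^{-2}R_\sigma^2)$. Integration by parts gives
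\[
E(s)=\int_{t=s}\mu(R-\bar R)R_t\,d\sigma+\int_{t=\sigma^2<s}(R-\bar R)\,\cB_0R\,d\sigma-\iint_{t<s}(R-\bar R)\,\cL_0R .
\]
The first term is at most $C\delta\sqrt s\,E'(s)$, by the Poincar\'e inequality on the segment.

For the other two, cover $\{t<s\}$ by a dyadic chain of overlapping pieces $\Pi_{s'}$. On such a piece and on its boundary, the average deviation of $R$ from its mean over the piece is at most $Cs'^{1/4}E(s)^{1/2}$. Summation along the chain bounds the averages of $|R-\bar R|$ by $Cs^{1/4}E(s)^{1/2}$. By \eqref{data}, the integral of $|\cL_0R|$ over $\Pi_{s'}$ and that of $|\cB_0R|\,d\sigma$ over its curved boundary are $O(s'^{(\gamma-1)/2})$. These bounds are summable because $\gamma>1$. Young's inequality now yields
\[
E(s)\leq C\delta\sqrt s\,E'(s)+Cs^{\gamma-1/2}.
\]
For $s\geq C_\gamma\delta^2$, the coefficient of $E'$ is at most $s/\gamma$. There $(s^{-\gamma}E)'\geq-Cs^{-3/2}$. Integrate from $s$ to a fixed value, at which $E$ is bounded by \eqref{section}. This gives $E(s)\leq Cs^{\gamma-1/2}$. Since $E$ is increasing, the bound extends to all $s\geq\delta^2$.

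Thus the rescaled gradient of $R$ on $\Pi_s$ has $L^2$ norm $O(s^{\gamma/2})$. By \eqref{slab} and \eqref{data}, all rescaled $(t,\sigma)$-derivatives of positive order have this size pointwise. So does $R$ itself, since it vanishes on the rim. The argument applies in turn to each $\partial_y^\alpha R$. The terms in which $\partial_y$ falls on $\mu$ satisfy \eqref{data} by the bounds already obtained. Hence $R\in S^\gamma$.

By iteration $R\in S^{N-1/2}$. As $N$ is arbitrary, all derivatives of $U=P+R$ are bounded.

\paragraph{6. The function $Z$.}
By \eqref{thin}, $Z_\zeta$ is bounded with all derivatives. It suffices to treat $Z_0(x)=Z(x,m(x))$. Substituting $Z=Z_0+\int_m^\zeta Z_\zeta$ in the boundary condition shows that $\sigma Z_0$ is bounded with all derivatives on the boundary. Away from the rim this is enough. Near the rim, $(\sigma,y)$ are coordinates on the boundary. Division by $\sigma$ bounds all derivatives of the even function $Z_0(\sigma^2,y)$, and Whitney's theorem bounds those of $Z_0(t,y)$.\hfill$\square$

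\subsection{Proof of Lemma~\ref{fourth}}

In this proof and the next, a function is $O(\delta^2)$ if it and each of its derivatives are bounded by $C\delta^2$. Lemma~\ref{reg} and \eqref{thin} give
\begin{equation}\label{small}
X_\zeta=\delta^2\nabla_xZ=O(\delta^2),\qquad Z_{\zeta\zeta}=-\delta^2(\Delta_x+\lambda)Z=O(\delta^2).
\end{equation}
The limit of $Z_\zeta$ is the function
\begin{equation}\label{a}
a(x)=-(\Delta u+\lambda u+c).
\end{equation}

Put
\[
\ell=\nabla h/h,\qquad \omega=\nabla m+(\zeta-m)\ell,\qquad Y=Z-\omega\cdot X .
\]
The boundary condition says that $Y=0$ at $\zeta=m\pm h$. Since $\omega$ is affine in $\zeta$, \eqref{small} gives $Y_{\zeta\zeta}=O(\delta^2)$. Integration on vertical segments gives $Y=O(\delta^2)$. Therefore $Z\to\omega\cdot\nabla u$, and
\[
a=\ell\cdot\nabla u .
\]
As $\nabla u(x_0)=0$, we have $a(x_0)=0$. This is the first assertion.

Let $x(\zeta)$ solve $x'=-\delta^2\omega(x,\zeta)$ with $x(\zeta_j)=x_j$. The curve stays within $C\delta^2$ of the vertical line through $p_j$, and $(\zeta-m)/h$ increases along it. Let $z_\pm$ be the parameters at which this ratio equals $\pm1$. Differentiation along the curve is the operator $\partial_\zeta-\delta^2\omega\cdot\nabla_x$. Hence $f'=\delta^2Y$, which vanishes at $z_\pm$. Since $Y=O(\delta^2)$,
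\[
|f''''-\delta^2Y_{\zeta\zeta\zeta}|\leq C\delta^6 .
\]
By \eqref{small},
\[
\delta^{-2}Y_{\zeta\zeta\zeta}=-(\Delta_x+\lambda)Z_\zeta-3\ell\cdot\nabla_xZ_\zeta-\omega\cdot\nabla_xZ_{\zeta\zeta}\longrightarrow-(\Delta a+\lambda a+3\ell\cdot\nabla a).
\]

We evaluate the limit at $x_0$. Write $H=D^2u(x_0)$. From $a=\ell\cdot\nabla u$ we get $\nabla a=H\ell$ there, and \eqref{a} gives $\nabla\Delta u=-H\ell$. Thus
\[
\Delta a=2\tr(H\,D\ell)-\ell\cdot H\ell .
\]
Since $D\ell+\ell\otimes\ell=D^2h/h$, it follows that
\[
\Delta a+\lambda a+3\ell\cdot\nabla a=2\tr(H\,D\ell)+2\ell\cdot H\ell=\frac2h\tr(H\,D^2h).
\]
This proves \eqref{key}. If $m=0$, then $\omega$ is odd in $\zeta$ and $x(\zeta)$ is even. This gives the last assertion.\hfill$\square$

\subsection{Proof of Lemma~\ref{rim}}

Suppose that $p_j$ are such points. Then $\nabla u(x_0)=0$ and $H=D^2u(x_0)\leq0$. Consider the vector field $\cB=\nabla_x\Phi\cdot\nabla_x+\delta^{-2}\Phi_\zeta\partial_\zeta$ and the function
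\[
Y=\cB U=\nabla_x\Phi\cdot X+\Phi_\zeta Z .
\]
It is bounded with all derivatives and vanishes on $\{\Phi=0\}$, where $\nabla\Phi\neq0$. So $Y=\Phi F$, with $F$ bounded with all derivatives.

For fixed $x$ we have $\Phi=(\zeta-\zeta_-)(\zeta-\zeta_+)$. Thus $F$ is the second divided difference of $Y$ at $\zeta_-,\zeta_+,\zeta$. Consequently $F$ and $F_\zeta$ are values of $Y_{\zeta\zeta}/2$ and $Y_{\zeta\zeta\zeta}/6$ on the same vertical segment. Formulas \eqref{small} and \eqref{a} hold up to the rim. They give
\[
|F_\zeta|\leq C\delta^2,\qquad F\to2a .
\]
The limit of the identity $Y=\Phi F$ at $\zeta=m$ is
\begin{equation}\label{rimid}
\nabla\varphi\cdot\nabla u=2a\varphi .
\end{equation}

At $p_j$ we have $Y=0$ and $\Phi<0$, so $F=0$. Hence $a(x_0)=0$ and $\tr H<0$. At the same point,
\[
\Phi\,\cB F=\cB Y=D^2U(\cB,\cB)\leq0,
\]
so $\cB F\geq0$. Now $\delta^{-2}F_\zeta$ is bounded, $\Phi_\zeta(p_j)\to0$, and $\nabla_x\Phi(p_j)\to-\nabla\varphi(x_0)$. Therefore
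\begin{equation}\label{rimsign}
\nabla\varphi\cdot\nabla a\leq0\quad\text{at }x_0 .
\end{equation}

The gradient of \eqref{rimid} at $x_0$ gives $H\nabla\varphi=0$. Its Laplacian, together with $\nabla\Delta u(x_0)=-\nabla a(x_0)$, gives
\[
2\tr(H\,D^2\varphi)=5\,\nabla\varphi\cdot\nabla a\quad\text{at }x_0 .
\]
The matrix $H$ is nonzero and negative semidefinite, and its range lies in $(\nabla\varphi)^\perp$. By \eqref{convex} the left side is positive. This contradicts \eqref{rimsign}.\hfill$\square$

\subsection{Proof of Lemma~\ref{grad}}

This is the classical maximum principle method of \cite{PP,LY}. Let $P=|\nabla u|^2+\lambda(u+2)^2$ have a maximum at a point where $\nabla u\neq0$. If the point is interior, $\nabla P=0$ shows that $-\lambda(u+2)$ is an eigenvalue of $D^2u$. Then
\[
\tfrac12\Delta P=|D^2u|^2-\lambda^2u(u+2)\geq2\lambda^2(u+2)>0,
\]
which is impossible. At a boundary point, differentiation of the Neumann condition gives $\partial_\nu P=-2\,\mathrm{II}(\nabla u,\nabla u)$, where $\mathrm{II}$ is the second fundamental form. Since $\partial_\nu P\geq0$, this form is not positive definite. In an ovaloid we conclude that $P\leq\lambda(\max u+2)^2$, and \eqref{gradbound} follows.\hfill$\square$

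\subsection{Proof of Lemma~\ref{insertion}}

Write $\lambda=\lambda_1(h)$, and let $u$ be the eigenfunction in the definition of type. Put $\bar h=h_r^0$ and $\tilde h=h_r^q$. Both weights lie between fixed positive constants and converge to $h$ almost everywhere. By the min--max principle and compactness, their eigenvalues converge to those of $h$. Their first positive eigenvalues $\bar\lambda,\tilde\lambda$ are therefore simple, and suitably normalized eigenfunctions converge to $u$ in $H^1(B)$. Simplicity gives the stated parities.

\textbf{The radial layer.} Let $\bar u\to u$ be the eigenfunction for $\bar h$. The convergence is smooth inside $B$. In a fixed annulus next to $\partial B$ the weight $\bar h$ is radial, so each $\partial_\theta^l\bar u$ solves the same equation and boundary condition. Caccioppoli's inequality bounds all these functions in $H^1$ on smaller annuli. They are therefore equicontinuous, and $\partial_\theta^l\bar u\to\partial_\theta^lu$ uniformly near $\partial B$.

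In this annulus the equation integrates to
\[
s\bar h\,\bar u_s=\int_s^1\sigma\bar h\,\bigl(\bar\lambda\bar u+\sigma^{-2}\bar u_{\theta\theta}\bigr)\,d\sigma .
\]
As $r\to0$ and $x\to e$, the bracket tends to $\lambda(1-A)$ and $s\bar h/\rho(t)\to h(e)$. Also $\bar u_\theta=0$ on $\theta=0$. Hence, in this joint limit,
\[
\bar u_s=\lambda\bigl(1-A+o(1)\bigr)rW'(t),\qquad \bar u_\theta=-\lambda\bigl(A+o(1)\bigr)\theta .
\]
In particular $|\nabla\bar u|\leq C|x-e|$ near $e$. Integrate these formulas, and use uniform convergence away from $e$. For small $r$ we obtain
\begin{equation}\label{layer}
\bar u(e)-\bar u(x)\geq c|x-e|^2\ \text{ on }\overline B,\qquad \frac{\bar u(e)-\bar u}{\lambda r^2}\to w_A^0\ \text{ locally uniformly on }\overline\Hp.
\end{equation}

\textbf{The dent.} The difference $\tilde h-\bar h$ is bounded and is supported in two patches of diameter $O(r)$, on which $|\nabla\bar u|\leq Cr$. Since $\int\rho q=0$, the integral of $(\tilde h-\bar h)\bar u$ over each patch is $O(r^3)$. Let $\psi\in H^1(B)$. Its mean over a rectangle of size comparable to $r$ around a patch is at most $Cr^{-1}\|\psi\|_{L^2}$. Subtracting this mean and using the Poincar\'e inequality, we find
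\[
\Big|\int_B\tilde h\,(\nabla\bar u\cdot\nabla\psi-\bar\lambda\bar u\psi)\Big|
=\Big|\int_B(\tilde h-\bar h)(\nabla\bar u\cdot\nabla\psi-\bar\lambda\bar u\psi)\Big|\leq Cr^2\|\psi\|_{H^1}.
\]
Let $\tilde u$ be the projection of $\bar u$ on the first eigenspace for $\tilde h$. All other eigenvalues stay away from $\bar\lambda$, so the eigenfunction expansion gives
\[
\|\tilde u-\bar u\|_{H^1}+|\tilde\lambda-\bar\lambda|\leq Cr^2 .
\]
Thus $v_r=(\bar u-\tilde u)/(\lambda r^2)$ is bounded in $H^1(B)$. It has zero normal derivative, and
\[
\lambda r^2\dv(\tilde h\nabla v_r)=\bar h\,\nabla(\tilde h/\bar h)\cdot\nabla\bar u+\tilde h\,(\tilde\lambda\tilde u-\bar\lambda\bar u).
\]
The right side is $O(r)$ in $L^2(B)$. At scale $r$ the weight $\tilde h$ is bounded with all derivatives. The rescaled $H^2$ estimate therefore bounds the oscillation of $v_r$ by a constant on the intersection of $B$ with any disc of radius $r$. Hence
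\begin{equation}\label{linear}
|v_r(x)-v_r(e)|\leq C\bigl(1+|x-e|/r\bigr).
\end{equation}
With the $L^2$ bound this gives $v_r(e)=O(1/r)$, so $\tilde u(e)\to1$. Put $u_r=\tilde u/\tilde u(e)$. By \eqref{layer} and \eqref{linear}, its maximum points lie within $Cr$ of $e$.

The functions in \eqref{blowup} are locally bounded. By elliptic estimates they converge smoothly on $\overline\Hp$, along subsequences, to a Neumann solution of $\dv(k\nabla w)=k$. The limit has the form $w_A^0+v$ with $v(0)=0$. Scale invariance of the planar Dirichlet integral gives $v\in\cD$. Functions of bounded support are dense in $\cD$ modulo constants, so $v$ solves \eqref{corrector}. This proves \eqref{blowup}.

Finally, suppose $w_A^q\geq c(t^2+y^2)$. Then $D^2w_A^q(0)$ is positive definite, with trace one. Since $\nabla u_r(e)=0$, the $C^2$ convergence shows that $e$ is the only maximum point of $u_r$. Its tangential share tends to $\partial_y^2w_A^q(0)\in(0,1)$.\hfill$\square$

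\subsection{Proof of Lemma~\ref{dents}}

\textbf{Part (i).} Take $A=A_*$. For $q\in\cQ$ put $I(q)=\partial_y^2v_1(0)$, with $v_1$ as in \eqref{first}. We claim that the linear functional $I$ is not zero.

For $\xi\neq0$, let $\phi(t,\xi)$ be the decaying solution of $(\rho\phi_t)_t=\xi^2\rho\phi$ with $-\rho(0)\phi_t(0,\xi)=1$. It is positive and decreasing in $t$. Put $G=\xi^2\phi$. Dirichlet's principle and a change of scale give, for $\xi>0$,
\begin{equation}\label{symbol}
\frac{\xi}{G(0,\xi)}=\min_{\psi(0)=1}\int_0^\infty\rho(t/\xi)\,(\psi'^2+\psi^2)\,dt .
\end{equation}
This quantity lies in $[\rho(0),1]$. It tends to $1$ as $\xi\to0$ and to $\rho(0)<1$ as $\xi\to\infty$. In particular $0<G\leq C|\xi|$.

Apply the Fourier transform in $y$ to the equation for $\partial_y^2v_1$, which belongs to $H^1(\Hp)$. Multiplication by $\rho\phi$ and integration in $t$ give
\[
I(q)=-\frac1{2\pi}\iint\rho\,G\,\bigl[(1-A)W'\hat q_t-A(\xi\hat q)_\xi\bigr]\,dt\,d\xi .
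\]
Suppose $I=0$ on $\cQ$. By approximation in the Schwartz topology, the integral also vanishes when $\hat q$ is the product of a function in $C_c^\infty(0,1)$ and an even function in $C_c^\infty(\R\setminus\{0\})$. Hence
\[
(1-A)(\rho W'G)_t=A\rho\,\xi G_\xi\qquad(0<t<1,\ \xi>0).
\]
Let $t\to0$, using $W'(0)=0$ and $(\rho W')'=\rho$. We get $(1-A)G(0,\xi)=A\xi G_\xi(0,\xi)$. So \eqref{symbol} is a constant multiple of a power of $\xi$. Such a function cannot have two different finite positive limits at $0$ and $\infty$. The claim follows.

Choose $q$ with $I(q)>0$. By \eqref{expand}, $\partial_y^2w_{A_*}^{\tau q}(0)>A_*$ for small $\tau>0$. The difference $w_A^{\tau q}-w_A^0$ vanishes at $0$ with its gradient, so \eqref{expand} bounds it by $C\tau(t^2+y^2)$, uniformly in $A$. Fix a small $\tau$. Then $\tau q$ is a dent, and both inequalities hold for $A$ near $A_*$.

\textbf{Part (ii).} First take $A=1$, so that $w_1^0=y^2/2$. As in the perturbation step of \cite{deDios}, we prescribe the first variation and solve for the weight. Choose $f\in C_c^\infty(0,1)$ with a negative minimum attained only at $1/2$. Choose even functions $\chi_0,\chi_1\in C_c^\infty(\R)$ with
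\[
\chi_0=1+\Gamma y^4,\qquad \chi_1=-y^2/2\qquad\text{near }y=0,
\]
where $\Gamma$ is a large constant. Put $v_1=f\chi_0+(Lf)\chi_1$. Then
\[
Lv_1=f\chi_0''+(Lf)(\chi_0+\chi_1'')+(L^2f)\chi_1
\]
is even in $y$ and vanishes at $y=0$. So $Lv_1/y$ is smooth, odd and compactly supported, and
\[
q(t,y)=\int_y^\infty\frac{Lv_1(t,y')}{y'}\,dy'
\]
is even and compactly supported in $(0,1)\times\R$. We have $-Lv_1=yq_y$, which is \eqref{first}. Also $\int\rho q=-\int\rho yq_y=\int\rho Lv_1=0$, so $q\in\cQ$. Direct differentiation gives
\[
q_{yy}(t,0)=-12\Gamma f+\tfrac12L^2f .
\]

Let $w=w_1^{\tau q}$ and $k=\rho(1+\tau q)$. By \eqref{expand}, locally uniformly,
\[
\tr(D^2w\,D^2k)=\tau\bigl(\rho''\,\partial_t^2v_1+\rho\,q_{yy}\bigr)+O(\tau^2).
\]
Since $v_1(t,0)=f(t)$ and $f(1/2)<0$, we can fix $\Gamma$ so that the bracket is positive at $(1/2,0)$. Let $N\subset\Hp$ be a closed disc about that point on which it stays positive. We have $v_1\geq f(t)-Cy^2$. So, for small $\tau>0$, \eqref{expand} gives
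\[
w\geq y^2/4+\tau f(t)-C\tau^2\ \text{ on }\overline\Hp,\qquad w(1/2,0)\leq\tau f(1/2)+C\tau^2 .
\]
Outside $N$, either $|y|$ or $f(t)-f(1/2)$ is bounded below by a positive constant. Both assertions therefore hold for $A=1$ and a fixed small $\tau$, for which $\tau q$ is a dent. Finally,
\[
w_A^{\tau q}=Aw_1^{\tau q}+(1-A)w_0^{\tau q},
\]
and $w_0^{\tau q}$ is smooth and bounded below. Hence they persist for $A$ near $1$.\hfill$\square$

\end{document}
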